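# The capacity of Gaussian relay networks is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm approximates the Shannon capacity of a Gaussian relay network within any constant factor. This holds for one source, one destination, single-antenna nodes, fixed known gains and six hops. No algorithm achieves a computable additive error sublinear in the number of nodes either, so the linear gap of Avestimehr, Diggavi and Tse is order-optimal among all computable approximations. Constant-factor approximation is also impossible for discrete memoryless relay networks. The proof reduces from MIP\* = RE, using a new converse that extracts a quantum strategy for a two-player game from an arbitrary classical relay code.

## 1. Introduction

Xie [1, §II] considers the network

$$Y_v(t)=\sum_{u\ne v} g_{uv}X_u(t)+Z_v(t),\tag{1}$$

in which each node sends a message to a prescribed set of nodes. For certain symmetric topologies he finds the best all-to-all rate without beamforming. The goal behind this line of work, going back to Cover and El Gamal [2], is a capacity formula for arbitrary networks. We show that no computable formula exists, even approximately, and even for a single message.

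**Model.** There are $n$ nodes, including a source and a destination. The noises in (1) are independent $\mathcal N(0,1)$. Relays apply arbitrary causal, possibly randomized, maps. A code of length $T$ must satisfy $\mathbb E\sum_t X_v(t)^2\le Tw_v$. The gains are nonnegative, and $g_{uv}^2$ and $w_v>0$ are rational. The capacity $C$ is the supremum of the rates, in nats, achievable with vanishing error probability.

Rescaling the gains makes all powers equal. For the layered networks used here, the complex model of [1] simply doubles $C$.

### Previous results

*Approximation.* Let $\bar C$ be the cut-set bound. Avestimehr, Diggavi and Tse [3] proved $\bar C-C=O(n)$, with better constants in [4, 5]. They also proved $\bar C/C\le 2\Delta(\Delta+1)$ for maximum degree $\Delta$. Niesen and Diggavi [6] obtained a constant factor for symmetric diamond networks. Wu and Özgür [8], with a reduction of Courtade and Özgür [7], showed that $\bar C-C$ can be linear in $n$. That lower bound concerns only the cut-set formula, and it does not exclude a constant factor.

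*Undecidability.* Capacity is uncomputable for channels with memory [9]. Agarwal [10] raised the corresponding question for memoryless networks. Exact solvability of network coding with several messages is undecidable [11, 12], but this does not rule out approximating capacity. Leditzky, Alhejji, Levin and Smith [13] used nonlocal games to prove NP-hardness results for multiple-access channels, whose unassisted capacity is computable.

### New results

Put $c_*=\frac12\ln\frac76>0.077$.

**Theorem 1.** There is an algorithm that, given a Turing machine $\mathfrak M$ and an integer $K\ge2$, outputs a finite list of six-hop layered Gaussian networks such that:

- if $\mathfrak M$ halts, some network in the list has $C\ge c_*$;
- if $\mathfrak M$ does not halt, every network in the list has $C\le 80/K$.

All the networks have the same number $n$ of nodes, and $K\le n\le K^{\kappa}$, where $\kappa$ depends only on $\mathfrak M$.

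**Corollary 2.** The following hold for Gaussian relay networks.

(a) Fix $0<\varepsilon<0.07$. Every algorithm that enumerates only networks with $C<0.07$ misses some network with $C\le\varepsilon$. In particular, no algorithm distinguishes $C\ge0.07$ from $C\le\varepsilon$.

(b) For computable $f(n)=n^{o(1)}$, no algorithm always outputs $\hat C$ with $C\le\hat C\le f(n)C$.

(c) For computable $f(n)=o(n)$, no algorithm always outputs $\hat C$ with $|\hat C-C|\le f(n)$.

By [3], a polynomial factor and a linear additive error are both attainable. Part (a) shows that the infimum of any computable family of converse bounds is loose by an unbounded factor.

**Theorem 3.** Corollary 2(a) also holds for single-source, single-destination discrete memoryless networks with finite alphabets, rational transition probabilities and no cost constraints.

Our first Gaussian lemma also gives a simple explicit separation. We know of no earlier Gaussian example with $\bar C/C$ unbounded.

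**Proposition 4.** For every $m\ge2$ there is a Gaussian network with $2m+2$ nodes and $\bar C/C\ge0.24\sqrt m$.

**Idea of the proof.** A relay with little power can forward only a subspace of its received block. We build a network in which weak signals add up coherently when these subspaces form a perfect quantum strategy for a game. The block length plays the role of the Hilbert space dimension. The main work, in Sections 4 and 5, is to show that nonlinear codes cannot succeed without a good strategy.

**Notation.** $|\cdot|$ is the Euclidean norm and $\|\cdot\|_F$ is the Frobenius norm. For vectors $v_1,\dots,v_k$ we write $\bar v=k^{-1/2}\sum_i v_i$. "Standard" means $\mathcal N(0,I)$.

## 2. Projection games

A *projection game* consists of:

- finite question sets $\mathcal X,\mathcal Y$ and answer sets $\mathcal A,\mathcal B$;
- a rational distribution $\mu$ on $\mathcal X\times\mathcal Y$ with positive marginals $\mu_x,\mu_y$;
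- partial maps $\pi_{xy}:\mathcal A\to\mathcal B$.

The players win if $\pi_{xy}(a)=b$. Write $(x,a)\to(y,b)$ if $\mu(x,y)>0$ and $\pi_{xy}(a)=b$. Define

$$\omega=\sup\ \frac1d\sum_{(x,a)\to(y,b)}\mu(x,y)\operatorname{tr}(P_{x,a}Q_{y,b}).\tag{2}$$

The supremum is over all $d$ and all real positive semidefinite $d\times d$ matrices with $\sum_aP_{x,a}\preceq I$ and $\sum_bQ_{y,b}\preceq I$. Measuring a maximally entangled state shows that $\omega$ is at most the entangled value $\mathrm{val}^*$.

Call the game *perfect* if, for some $d$, there are real orthogonal projections with $\sum_aP_{x,a}=I=\sum_bQ_{y,b}$ and

$$\sum_{a:\,(x,a)\to(y,b)}P_{x,a}=Q_{y,b}\qquad\text{whenever }\mu(x,y)>0.\tag{3}$$

We use two known theorems.

**MIP\* = RE [14].** From $\mathfrak M$ one can compute a finite two-player game with rational question distribution and the following properties. If $\mathfrak M$ does not halt, then $\mathrm{val}^*\le\frac12$. If $\mathfrak M$ halts, there is a value-one "PCC" strategy. Such a strategy gives projective measurements $E^{1,q},E^{2,q}$ on one finite-dimensional space, such that $E^{1,q_1}$ and $E^{2,q_2}$ commute for every pair $(q_1,q_2)$ that is asked, and $E^{1,q_1}_{a_1}E^{2,q_2}_{a_2}=0$ for rejected answers.

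**Parallel repetition [15, Theorem 1].** There are absolute constants $c_1,c_2>0$ such that every projection game $\mathcal G$ satisfies
$$\mathrm{val}^*(\mathcal G^{\otimes t})\le\big(1-c_1(1-\mathrm{val}^*(\mathcal G))^{c_2}\big)^{t/2}.$$

The following consequence is known; see [16]. We derive the exact form we need.

**Lemma 5.** From $\mathfrak M$ and $K\ge2$ one can compute a projection game of size $K^{O_{\mathfrak M}(1)}$ that is perfect if $\mathfrak M$ halts and has $\omega\le K^{-8}$ otherwise.

*Proof.* Start from the game of [14]. Let $x=(q_1,q_2)$ and $y=(i,q_i)$, with $i$ uniform in $\{1,2\}$. Put $\pi_{xy}(a_1,a_2)=a_i$ for accepted pairs, and leave it undefined otherwise.

If $\mathfrak M$ halts, take $P_{x,(a_1,a_2)}=E^{1,q_1}_{a_1}E^{2,q_2}_{a_2}$ and $Q_{y,b}=E^y_b$. Viewed as real matrices of twice the size, these satisfy (3).

Conversely, suppose projective measurements $A^x,B^y$ on a state $\psi$ lose the new game with probability $\epsilon$. Let $A^{x,i}$ be the marginals of $A^x$. Measure families of vectors by $(\mathbb E\sum_{\text{answers}}|\cdot|^2)^{1/2}$. In this norm, $A^{x,i}_a\psi$ and $B^{i,q_i}_a\psi$ are within $2\sqrt\epsilon$.

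In the original game, let the first player resample $x'$ given $q_1$ and measure $A^{x',1}$. Let the second measure $B^{2,q_2}$. Three uses of the bound show that $A^{x',1}_{a_1}B^{2,q_2}_{a_2}\psi$ is within $6\sqrt\epsilon$ of $A^x_{a_1a_2}\psi$. The rejected part of the latter has norm at most $\sqrt\epsilon$, so these players lose with probability at most $49\epsilon$.

Thus the new game has $\mathrm{val}^*\le0.99$ if $\mathfrak M$ does not halt. Repeat it $O(\log K)$ times. Tensor products preserve (3). ∎

## 3. The network

Take the game of Lemma 5, let $r=|\mathcal Y|$, and set

$$\delta^2=\frac1{Kr},\qquad \gamma=1+\frac{K^2}{\delta^2},\qquad \ell=4K\gamma,\qquad k=\big(40K^2\gamma^2|\mathcal A|\big)^8.$$

Append to each of the two questions an independent uniform label in $[\ell]$, ignored by $\pi$. This preserves perfection. It also preserves $\omega$, since strategies can be averaged over the labels. From now on we use this enlarged game, for which

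$$\mu_x,\ \mu_y,\ \mu(y|x)\le1/\ell,\qquad |\mathcal Y|=r\ell.\tag{4}$$

A *budget* consists of positive multiples $p_{x,a}$ of $1/|\mathcal A|$ and $q_{y,b}$ of $1/|\mathcal B|$, with $\sum_ap_{x,a}\le2$ and $\sum_bq_{y,b}\le2$. There are finitely many budgets. For each one, the list in Theorem 1 contains the following network. Unlisted gains are zero.

| Layer | Node | Hears | Gain | Power |
|---|---|---|---|---|
| 0 | source | | | $1$ |
| 1 | $(x,i)$, $i\in[k]$ | the source | $\sqrt{\mu_x/k}$ | $2$ |
| 2 | $(x,i,a)$ | $(x,i)$ | $1$ | $3p_{x,a}$ |
| 3 | $(x,a,y,b)$ with $(x,a)\to(y,b)$ | $(x,i,a)$ for all $i$ | $\sqrt{\mu(y\mid x)/k}$ | $4$ |
| 4 | $(y,b)$ | $(x,a,y,b)$ for all $x,a$ | $\sqrt{\mu(x\mid y)}$ | $5q_{y,b}$ |
| 5 | $(y,b)'$ | $(y,b)$ | $1$ | $6$ |
| 6 | destination | all $(y,b)'$ | $\sqrt{\mu_y}$ | $1$ |

The number of nodes is at least $k\ge K$ and at most $K^{O_{\mathfrak M}(1)}$.

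**Proposition 6.** If the game is perfect, some budget gives $C\ge c_*$.

*Proof.* Take projections as in (3). Round up to a budget with $p_{x,a}\ge\operatorname{tr}P_{x,a}/d$ and $q_{y,b}\ge\operatorname{tr}Q_{y,b}/d$.

Divide time into blocks of length $d$. Each relay multiplies a received block by a matrix and sends the result during the next block. The matrix is $I$ in layer 1, $P_{x,a}$ in layers 2 and 3, and $Q_{y,b}$ in layers 4 and 5.

The projections of one measurement have orthogonal ranges spanning $\mathbb R^d$. So the projected noises of nodes that differ only in their answers are the components of a single standard vector.

Let the source send $X\in\mathbb R^d$. The sum over $i$ of the outputs of $(x,i,a)$, divided by $\sqrt k$, is
$$P_{x,a}(\sqrt{\mu_x}X+W_x),$$
where $W_x\sim\mathcal N(0,2I)$ collects the noise of layers 1 and 2. By (3), node $(y,b)'$ sends
$$Q_{y,b}\Big(\sqrt{\mu_y}X+\sum_x\sqrt{\mu(x|y)\mu(y|x)}\,W_x+W_y\Big),$$
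where $W_y\sim\mathcal N(0,3I)$ collects the noise of layers 3 to 5. All $W_x$ and $W_y$ are independent. The destination receives
$$X+\sum_x\sqrt{\mu_x}W_x+\sum_y\sqrt{\mu_y}W_y+Z=X+\mathcal N(0,6I).$$

Use independent zero-mean, unit-power codes for this channel on the $d$ coordinates. They approach rate $c_*$ and have time-averaged $\mathbb EXX^\top\preceq I$. Blocks received in layer $s$ then have averaged second-moment matrix at most $(s+1)I$, so all power constraints hold. ∎

## 4. Three Gaussian lemmas

For a random vector $\zeta$ and a random variable $V$, define
$$\mathcal W(\zeta\mid V)=\min\mathbb E|\zeta-\zeta^*|^2,$$
where $\zeta^*$ has the law of $\zeta$ and is independent of $V$. Equivalently, $\mathcal W$ is the expected squared Wasserstein distance between the conditional and unconditional laws of $\zeta$.

For standard $\zeta$, the inequalities of Jensen, Talagrand [20] and Gross [21] give, in this order,

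$$\mathbb E\big|\mathbb E[\zeta|V]\big|^2\le\mathcal W(\zeta\mid V)\le2I(\zeta;V)\le\mathbb E\big|\nabla\log p(\zeta|V)+\zeta\big|^2.\tag{5}$$

We use the following facts about a standard vector $G$.

- $I(\xi;\xi+G)\le\frac12\mathbb E|\xi|^2$ for $\xi$ independent of $G$.
- $\|\mathbb E\,\xi G^\top\|_F^2\le\mathbb E|\xi|^2$ for any $\xi$ (Bessel's inequality).
- A square-integrable vector-valued $f$ has an orthogonal Hermite expansion $\sum_{s\ge0}f_s$, with $f_1(z)=\mathbb E[f(G)G^\top]z$. The Jacobians $\nabla f_s$ are orthogonal, and $\mathbb E\|\nabla f_s\|_F^2=s\,\mathbb E|f_s|^2$. Moreover,

$$\mathbb Ef\big(\rho z+\sqrt{1-\rho^2}\,G\big)=\sum_s\rho^sf_s(z).\tag{6}$$

### 4.1 Separate weak receivers

The first lemma compares many weak receivers with one better auxiliary receiver. It says that they convey additional information only insofar as they forward their own noise. It builds on the use of reverse hypercontractivity [17], transport inequalities [18] and auxiliary receivers [19] in relay converses. We need a form that is dimension-free and sensitive to direction.

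**Lemma 7.** Let $\Theta$, $H\sim\mathcal N(0,\Sigma)$ and standard vectors $Z_j$ be independent, with $\Sigma\succ0$. Let $M_j$ be a function of $L_j\Theta+Z_j$ and independent private randomness. If $L_j\Sigma L_j^\top\preceq\frac12I$ for all $j$, then
$$I\big(\Theta;(M_j)_j\mid\Theta+H\big)\le\sum_j\mathcal W\big(\Sigma^{1/2}L_j^\top Z_j\mid\Theta,M_j\big).$$

*Proof.* By a linear change of variables, assume $\Sigma=I$. Let $\lambda_{j,\theta}$ be the law of $M_j$ given $\Theta=\theta$. Let $\lambda'_{j,u}$ be the output law of receiver $j$ on input $L_ju+\mathcal N(0,I-L_jL_j^\top)$. Using $\prod_j\lambda'_{j,\Theta+H}$ as the reference law gives
$$I\big(\Theta;(M_j)_j\mid\Theta+H\big)\le\sum_j\mathbb E\,D(\lambda_{j,\Theta}\,\|\,\lambda'_{j,\Theta+H}).$$

Fix $j$ and $\theta$, and drop the index $j$. In an auxiliary experiment, let $Z=LH+\mathcal N(0,I-LL^\top)$, and let $M$ be the output on input $L\theta+Z$. Then $(Z,M)$ has its true law, while $M$ given $H$ has law $\lambda'_{\theta+H}$. Hence
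$$\mathbb E_HD(\lambda_\theta\|\lambda'_{\theta+H})=D(P_H\otimes P_M\|P_{HM})=\mathbb E_MD(P_H\|P_{H|M}).$$

Put $\zeta=L^\top Z$. Given $(Z,M)$, the law of $H$ is $\mathcal N(\zeta,I-L^\top L)$. For any copy $\zeta^*$ of $\zeta$ independent of $M$, we therefore have
$$P_{H|M}=\mathbb E\big[\mathcal N(\zeta,I-L^\top L)\mid M\big],\qquad P_H=\mathbb E\big[\mathcal N(\zeta^*,I-L^\top L)\mid M\big].$$
Since $I-L^\top L\succeq\frac12I$, joint convexity of divergence gives $\mathbb E_MD(P_H\|P_{H|M})\le\mathbb E|\zeta-\zeta^*|^2$. Minimize over $\zeta^*$ and average over $\theta$. ∎

### 4.2 Noisy sums

The next two lemmas show that if a noisy sum of many independent terms is uncorrelated with the sum of the underlying Gaussians, then it is nearly independent of that sum. The error per dimension must depend on the number of terms and not on the dimension, because the block length is unbounded.

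Let $(R_i,\xi_i)$, $i\in[k]$, be independent pairs. Each $R_i$ is standard in a common space of dimension at most $T$. The $\xi_i$ are square-integrable vectors of a common, arbitrary dimension. Let $G$ be standard and independent of all pairs. Put
$$V=\bar\xi+G,\qquad A=\frac1k\sum_i\mathbb E\,\xi_iR_i^\top,\qquad e=\frac1k\sum_i\mathbb E|\xi_i|^2.$$

**Lemma 8.** $\ \mathbb E\big|\mathbb E[\bar R|V]\big|^2\le\|A\|_F^2+3k^{-1/4}(T+e)$.

*Proof.* Let $m=\mathbb E[\bar R|V]$, so that $\mathbb Em=0$ and $\mathbb Emm^\top\preceq I$. Define
$$m_i=\mathbb E[m|\xi_i],\qquad H=\mathbb E[mG^\top],\qquad H_i=\mathbb E[mG^\top|\xi_i].$$
Then $\|H\|_{\rm op}\le1$ and $\|H\|_F^2\le\mathbb E|m|^2$. Centered functions of distinct $\xi_i$ are orthogonal, so

$$\sum_i\mathbb E|m_i|^2\le T,\qquad\sum_i\mathbb E\|H_i-H\|_F^2\le\mathbb E\big\|\mathbb E[mG^\top|\xi_1,\dots,\xi_k]\big\|_F^2\le T.\tag{7}$$

Let $\rho=k^{-1/4}$, and write $G=\rho G'+\sqrt{1-\rho^2}G''$ with independent standard $G',G''$. Put $O_i=\xi_i+k^{1/4}G'$. Then $V-k^{-1/2}O_i$ is independent of $(R_i,\xi_i,G')$. Hence $\mathbb E[m|\xi_i,G']$ is a function of $O_i$.

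Applying (6) conditionally on $\xi_i$ gives
$$\mathbb E[m|\xi_i,G']=m_i+\rho H_iG'+s_i,\qquad\mathbb E|s_i|^2\le\rho^4T=T/k,$$
where $s_i$ contains only Hermite degrees at least two in $G'$. So the function $h_i(O_i)=\sqrt k\,\mathbb E[m|\xi_i,G']-HO_i$ equals $u_i+v_i$, where
$$u_i=\sqrt k\,m_i-H\xi_i,\qquad v_i=k^{1/4}(H_i-H)G'+\sqrt k\,s_i.$$

We have $\mathbb E[v_i|R_i,\xi_i]=0$. By (7), the averages over $i$ of $\mathbb E|u_i|^2$ and $\mathbb E|v_i|^2$ are at most $2T+2e$ and $2T$. The average of $\mathbb E|h_i|^2$ is therefore at most $4T+2e$. By (5) and data processing,
$$\mathbb E\big|\mathbb E[R_i|O_i]\big|^2\le2I(\xi_i;O_i)\le k^{-1/2}\mathbb E|\xi_i|^2.$$
Cauchy–Schwarz now gives
$$\frac1k\sum_i\mathbb E\langle u_i,R_i\rangle=\frac1k\sum_i\mathbb E\big\langle h_i(O_i),\mathbb E[R_i|O_i]\big\rangle\le k^{-1/4}\sqrt{(4T+2e)e}\le\sqrt2\,k^{-1/4}(T+e).$$

Finally, $\mathbb E[m|R_i,\xi_i]=m_i$, so
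$$\mathbb E|m|^2=\mathbb E\langle m,\bar R\rangle=\operatorname{tr}(HA)+\frac1k\sum_i\mathbb E\langle u_i,R_i\rangle.$$
Use $\operatorname{tr}(HA)\le\frac12\mathbb E|m|^2+\frac12\|A\|_F^2$ and rearrange. ∎

**Lemma 9.** $\ \mathcal W(\bar R\mid V)\le2\|A\|_F^2+12k^{-1/8}(T+e)$.

*Proof.* Let $\eta=k^{-1/8}$. With fresh standard vectors $R_i^\perp$, put
$$R_i'=\sqrt{1-\eta}\,R_i+\sqrt\eta\,R_i^\perp,\qquad R_i''=\sqrt\eta\,R_i-\sqrt{1-\eta}\,R_i^\perp.$$
These two vectors are independent and standard.

Condition on all the $R_i'$ and apply Lemma 8 to the pairs $(R_i'',\xi_i)$. The matrix in that lemma becomes
$$A'=\frac1k\sum_i\mathbb E\big[\xi_i(R_i'')^\top\mid R_i'\big].$$
Its summands are independent and its mean is $\sqrt\eta A$. By Bessel's inequality, $\mathbb E\|A'\|_F^2\le\eta\|A\|_F^2+e/k$. Averaging and applying Jensen's inequality gives
$$\mathbb E\big|\mathbb E[\bar R''\mid\bar R',V]\big|^2\le\eta\|A\|_F^2+4k^{-1/4}(T+e).$$

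Given $V$, the law of $\bar R'$ is a Gaussian convolution. Differentiating it gives
$$\nabla\log p(\bar R'|V)=-\eta^{-1/2}\,\mathbb E[\bar R^\perp\mid\bar R',V]=-\bar R'+\sqrt{\tfrac{1-\eta}{\eta}}\ \mathbb E[\bar R''\mid\bar R',V].$$
By (5), $\mathcal W(\bar R'\mid V)\le\|A\|_F^2+4k^{-1/8}(T+e)$. Also $\mathbb E|\bar R-\bar R'|^2\le2\eta T$, so $\mathcal W(\bar R\mid V)\le4\eta T+2\mathcal W(\bar R'\mid V)$. This proves the claim. ∎

## 5. The converse

Fix any code of length $T$ for a network of Section 3. We allow each relay to see its entire received block before transmitting. Name the signals as follows.

- The source sends $X\in\mathbb R^T$.
- Node $(x,i)$ receives $Y_{x,i}=\sqrt{\mu_x/k}\,X+Z_{x,i}$.
- $F_{x,i}\in\mathbb R^{T|\mathcal A|}$ stacks the blocks sent by the nodes $(x,i,a)$. It is a function of $Y_{x,i}$ and private randomness, which includes the layer-2 noise.
- $S_x=k^{-1/2}\sum_iF_{x,i}$ has blocks $S_{x,a}$, and $S=(S_x)_x$.
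- For $j=(y,b)$, the layer-3 nodes feeding $j$ together receive $L_jS+Z_j$, where
$$L_jS=\big(\sqrt{\mu(y|x)}\,S_{x,a}\big)_{(x,a)\to(y,b)}.$$
- Node $j$ sends $X_j$, and its layer-5 neighbor receives $M_j$. Thus $M_j$ is a function of $L_jS+Z_j$ and private randomness.

The destination sees a randomized function of $M=(M_j)_j$.

**Proposition 10.** Suppose $\omega\le K^{-8}$. Let $c\ge1$, and suppose that $\mathbb E|X|^2$, every $\mathbb E|F_{x,i}|^2$ and every $\sum_b\mathbb E|X_{(y,b)}|^2$ are at most $cT$. Then
$$I(X;M)\le8cT/K.$$

*Proof.* Introduce auxiliary observations
$$U=X+\sqrt K\,G_0,\qquad U'=X+\sqrt K\,G_1.$$
All vectors denoted by $G$ in this proof are fresh, independent and standard.

**Step 1: extract matrices from the code.** Define
$$A_x=\frac1k\sum_i\mathbb E[F_{x,i}Z_{x,i}^\top\mid X],\qquad\hat A_x=\mathbb E[A_x\mid U].$$
The Bessel and Jensen inequalities give $\mathbb E\|\hat A_x\|_F^2\le cT$. We claim that

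$$\mathbb E\|A_x-\hat A_x\|_F^2\le cT/k.\tag{8}$$

Let $f(z)=\frac1k\sum_i\mathbb E[F_{x,i}\mid Y_{x,i}=z]$. Put $\theta=\sqrt{\mu_x/k}\,X$ and $\rho^2=K\mu_x/k\le1/(4k)$. Define $g(z)=\mathbb Ef(z+\sqrt{1-\rho^2}\,G)$.

The matrix $\nabla g(\theta+\rho G_0)$ is a function of $U$, because $\theta+\rho G_0=\sqrt{\mu_x/k}\,U$. Given $X$, expand $f(\theta+\cdot)=\sum_sf_s$. By (6),
$$\nabla g(\theta+\rho G_0)=A_x+\sum_{s\ge2}\rho^{s-1}\nabla f_s(G_0).$$
The last sum has mean square at most $\max_{s\ge2}s\rho^{2s-2}\cdot cT=2\rho^2cT$. Since $\hat A_x$ is the best mean-square estimate of $A_x$ from $U$, (8) follows.

Let $\Pi_x$ project onto the eigenspaces of $\hat A_x^\top\hat A_x$ with eigenvalue greater than $K^2$. Put $B_x=\hat A_x(I-\Pi_x)$. These matrices are functions of $U$, and

$$B_x^\top B_x\preceq K^2I,\qquad\mathbb E\operatorname{tr}\Pi_x\le cT/K^2.\tag{9}$$

Split $B_x$ into $T\times T$ blocks $B_{x,a}$, and define
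$$P_{x,a}=K^{-2}B_{x,a}^\top B_{x,a},\qquad Q_{y,b}=\sum_{(x,a):\,(x,a)\to(y,b)}\mu(x|y)P_{x,a}.$$
By (9), $\sum_aP_{x,a}\preceq I$, and hence $\sum_bQ_{y,b}\preceq I$. So for every value of $U$ these matrices are admissible in (2). This gives

$$\sum_{y,b}\mu_y\|Q_{y,b}\|_F^2=\sum_{(x,a)\to(y,b)}\mu(x,y)\operatorname{tr}(P_{x,a}Q_{y,b})\le K^{-8}T.\tag{10}$$

**Step 2: the nonlinear remainder carries little information.** Define
$$N_x=S_x-\sqrt{\mu_x}B_xX+\delta(\bar G_x+G_x'),\qquad\bar G_x=k^{-1/2}\sum_iG_{x,i},$$
and let $N=(N_x)_x$. We show that

$$I(X;N\mid U,U')\le3cT/K.\tag{11}$$

Condition on $U$. Then $N_x$ is a function of private randomness and of
$$\Big(\sqrt{\mu_x/k}\,X+Z_{x,i},\ \ -\delta^{-1}\sqrt{\mu_x/k}\,B_xX+G_{x,i}\Big)_{i\in[k]}.$$
This is a linear image $\tilde L_xX$ plus standard noise. Here
$$\tilde L_x^\top\tilde L_x=\mu_x\Gamma_x,\qquad\Gamma_x=I+\delta^{-2}B_x^\top B_x,\qquad I\preceq\Gamma_x\preceq\gamma I.$$
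Applying $\tilde L_x^\top$ to the noise gives $\sqrt{\mu_x}\,\bar\zeta_x$, where
$$\zeta_{x,i}=Z_{x,i}-\delta^{-1}B_x^\top G_{x,i}\sim\mathcal N(0,\Gamma_x).$$
By (4), $K\mu_x\gamma\le\frac14$. So Lemma 7 applies with $\Sigma=KI$ and yields

$$I(X;N\mid U,U')\le K\sum_x\mu_x\,\mathbb E\,\mathcal W_{X,U}(\bar\zeta_x\mid N_x),\tag{12}$$

where $\mathcal W_{X,U}$ is computed under the conditional law given $(X,U)$.

Now fix $(X,U)$ and $x$, and drop the index $x$. Observing $N_x$ is equivalent to observing $V=\bar\xi+G'$, where $\xi_i=\delta^{-1}F_i+G_i$. Since $\Gamma\Pi=\Pi=\Pi\Gamma$, the vectors
$$R_i=\Gamma^{-1/2}(I-\Pi)\zeta_i$$
are standard on $\ker\Pi$. The pairs $(R_i,\xi_i)$ are independent, and their cross-covariance nearly cancels:
$$\frac1k\sum_i\mathbb E\,\xi_iR_i^\top=\delta^{-1}(A-B)(I-\Pi)\Gamma^{-1/2}=\delta^{-1}(A-\hat A)(I-\Pi)\Gamma^{-1/2}.$$

Let $R^*$ attain $\mathcal W(\bar R\mid V)$. Then $\Gamma^{1/2}R^*+\Pi G''$ is a copy of $\bar\zeta$ independent of $V$. Hence
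$$\mathcal W(\bar\zeta\mid V)\le2\operatorname{tr}\Pi+\gamma\,\mathcal W(\bar R\mid V).$$
Apply Lemma 9, average over $(X,U)$, and use (8) and (9):
$$\mathbb E\,\mathcal W_{X,U}(\bar\zeta_x\mid N_x)\le\frac{2cT}{K^2}+\gamma T\Big[\frac{2c}{\delta^2k}+12k^{-1/8}\Big(1+\frac c{\delta^2}+|\mathcal A|\Big)\Big].$$
Since $\delta^{-2}\le\gamma$, the second term is at most $38c\gamma^2|\mathcal A|k^{-1/8}T\le cT/K^2$. With (12), this proves (11).

**Step 3: the game limits the linear part.** From $(U,U',N)$ one can compute
$$\hat S_x=N_x+\sqrt{\mu_x}B_xU'=S_x+\sqrt{K\mu_x}\,B_xG_1+\delta(\bar G_x+G'_x).$$
The Markov chain $(X,U,U',N)-S-M$ gives

$$I(X;M\mid U,U',N)\le I(X,U',N;M\mid U,\hat S)\le I(S;M\mid U,\hat S).\tag{13}$$

Condition on $U$ alone. Let $B$ stack the matrices $\sqrt{\mu_x}B_x$. Then $\hat S-S$ is Gaussian and independent of $S$, with covariance
$$\Sigma=KBB^\top+2\delta^2I.$$
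For $j=(y,b)$, the definitions and (4) give
$$(L_jB)^\top(L_jB)=K^2\mu_yQ_{y,b},\qquad L_jL_j^\top\preceq I/\ell.$$
Thus $L_j\Sigma L_j^\top\preceq\ell^{-1}(K^3+2\delta^2)I\preceq\frac12I$, and Lemma 7 applies with $\Theta=S$.

Let $Z_j^*$ attain $\mathcal W(Z_j\mid S,M_j)$, and put
$$J_j=\mathbb E\big[(Z_j-Z_j^*)(Z_j-Z_j^*)^\top\mid U\big],\qquad e_j=\mathbb E\big[|X_j|^2\mid U\big].$$
Both $Z_j$ and $Z_j^*$ are standard, so $J_j\preceq4I$. Still conditionally on $U$, (5) gives
$$\operatorname{tr}J_j\le2I(Z_j;M_j\mid S)\le2I(X_j;M_j)\le e_j.$$
Therefore $\|J_j\|_F\le2\sqrt{e_j}$. The $j$-th term in Lemma 7 is at most
$$\operatorname{tr}(L_j\Sigma L_j^\top J_j)\le2K^3\mu_y\|Q_{y,b}\|_F\sqrt{e_j}+2\delta^2e_j/\ell.$$

Sum over $j$ and average over $U$. The energy hypothesis and (4) give $\sum_{y,b}\mu_y\mathbb Ee_{(y,b)}\le cT$ and $\sum_j\mathbb Ee_j\le r\ell cT$. By Cauchy–Schwarz and (10),

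$$I(S;M\mid U,\hat S)\le2K^3\sqrt{K^{-8}T}\sqrt{cT}+2\delta^2rcT\le4cT/K.\tag{14}$$

**Step 4: conclude.** We have $I(X;U,U')\le\mathbb E|X|^2/K\le cT/K$. By (11), (13) and (14),
$$I(X;M)\le I(X;U,U')+I(X;N\mid U,U')+I(X;M\mid U,U',N)\le8cT/K.\qquad∎$$

## 6. Proofs of the main results

### Theorem 1

If $\mathfrak M$ halts, apply Lemma 5 and Proposition 6. Otherwise $\omega\le K^{-8}$. For every budget, the power constraints imply the hypotheses of Proposition 10 with $c=10$. Fano's inequality then gives $C\le80/K$. ∎

### Corollary 2

(a) Take $K\ge80/\varepsilon$. If the enumerator missed no network with $C\le\varepsilon$, it would list all the networks of Theorem 1 exactly when $\mathfrak M$ does not halt. Non-halting would then be recursively enumerable, which is false.

(b) Since $K\le n\le K^\kappa$, a search finds $K$ with $80f(n)/K<0.07$. Then $\mathfrak M$ halts if and only if some network in the list has $\hat C\ge0.07$.

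(c) Fix $K=8000$. Replace each network in the list by $m$ disjoint copies of it. Add a new source heard by the $m$ old sources, and a new destination hearing the $m$ old destinations. Give each new link signal-to-noise ratio $4^m$.

If $\mathfrak M$ halts, one of the new networks achieves rate $mc_*$: the old sources decode the message, each copy carries one part, and the old destinations forward the parts by time division.

If $\mathfrak M$ does not halt, the copies act independently on their inputs $X^{(h)}$. The information reaching the destination is therefore at most $\sum_hI(X^{(h)};M^{(h)})\le0.01\,mT$, by Proposition 10.

A search finds $m$ with $f(mn+2)<0.03m$. The estimates $\hat C$ then separate the two cases. ∎

### Theorem 3

*Construction.* Take the networks of Theorem 1, which have $n\ge40^8$. Put $h=n^{-10}$ and $L=10\lceil\log_2n\rceil$. Restrict the input of node $v$ to $\sqrt{w_v}\,(h\mathbb Z\cap[-L,L])$. Round each received value to the nearest point of $\mathcal O=h\mathbb Z\cap[-3L,3L]$.

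We next make the transition probabilities rational. At a given receiver, the noiseless signal $s$ takes finitely many algebraic values. The corresponding shifted Gaussian densities are linearly independent. By inverting their Gram matrix, one computes bounded functions $\psi_s$ with $\mathbb E\psi_s(s'+Z)=\mathbf 1\{s=s'\}$.

With probability $\tau=n^{-30}$, replace the rounded value by a uniform element of $\mathcal O$. Then, when the analog received value is $z$, add $\sum_s\epsilon_{s,o}\psi_s(z)$ to the probability of output $o$. Require $\sum_o\epsilon_{s,o}=0$, and take the $\epsilon_{s,o}$ small enough that each added term has magnitude at most $\tau/|\mathcal O|$.

The result is a valid randomized quantizer that differs from rounding with probability at most $2\tau$. The added terms shift the transition probabilities by exactly $\epsilon_{s,o}$, so we can effectively choose these probabilities to be rational.

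*Non-halting case.* A code for the discrete network is a code for the Gaussian network with powers multiplied by $L^2$. Proposition 10 gives $C\le80L^2/K$. Since $n\le K^\kappa$, a search finds $K$ for which this is below $\varepsilon$.

*Halting case.* Run the scheme of Proposition 6 with $X\sim\mathcal N(0,I_d)$. Every real symmetric matrix has constant diagonal in some orthonormal basis. Let layers 2 and 4 transmit in such bases for $P_{x,a}$ and $Q_{y,b}$, and let layers 3 and 5 undo the rotations. Then every coordinate sent by $v$ is centered Gaussian with variance at most $w_v\le10$. Every received coordinate has variance at most $7$.

Now run the same scheme with rounding, on the same noise. Clipping is 1-Lipschitz, and a Gaussian of standard deviation at most $4$ loses at most $32e^{-L^2/2}\le h^2$ in mean square when clipped at $L$ or more standard deviations. So each quantization, including the randomization, adds at most $4h$ to the root-mean-square error per coordinate.

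All gains and relay maps have norm at most $1$, so a hop multiplies this error by at most $n$. The error in the destination's block $\hat Y$ is therefore at most $20n^6h\le n^{-3}$. The maximum-entropy bound gives
$$\frac1dI(X;\hat Y)\ge-\frac12\ln\frac{\mathbb E|X-\hat Y/7|^2}{d}\ge-\ln\big(\sqrt{6/7}+n^{-3}\big)>0.07.$$
By data processing, the rounded source block has at least this much information with $\hat Y$. Successive blocks see a memoryless channel, so $C>0.07$.

The proof of Corollary 2(a) now applies unchanged. ∎

### Proposition 4

Let $m$ relays hear the source at signal-to-noise ratio $1/m$. Each relay is heard by its own helper, also at ratio $1/m$. The destination hears each helper at ratio $1$.

Evaluate the cut-set bound with independent Gaussian inputs. A cut with a helper on the source side has value at least $\frac12\ln2$. Any other cut, with $l$ relays on the source side, has value
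$$\tfrac12\ln\big(1+\tfrac{m-l}m\big)+\tfrac l2\ln\big(1+\tfrac1m\big)\ge\tfrac12\ln2.$$

For the converse, normalize the source power to $1$ and let $M_j$ be the block received by helper $j$. By (5), $\mathcal W(Z_j\mid X,M_j)\le T/m$. Apply Lemma 7 with $L_j=m^{-1/2}I$ and $\Sigma=\sigma I$, where $\sigma=\sqrt{m/2}\le m/2$:
$$I(X;M)\le I(X;X+H)+I(X;M\mid X+H)\le\frac T{2\sigma}+\frac{\sigma T}m=T\sqrt{2/m}.$$
Hence $\bar C/C\ge\frac12\ln2\cdot\sqrt{m/2}\ge0.24\sqrt m$. ∎

## 7. Scope

These results exclude any capacity characterization that a single algorithm can evaluate on all networks. In particular, the general problem of [1, §II] has no computable solution.

Our networks have unboundedly many nodes and freely chosen gains, and their relays are not required to decode. The results therefore do not settle computability for a fixed number of nodes, such as the three-node relay channel. They also do not cover distance-determined gains or the all-source all-cast special case of [1].
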